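\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}\newcommand{\K}{\mathcal K}
\newcommand{\Mb}{\overline M}
\DeclareMathOperator{\mult}{mult}\DeclareMathOperator{\Mor}{Mor}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}\par\smallskip}
\newcommand{\sub}[1]{\par\medskip\noindent{\bf #1}\ }
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1}\ \itshape}{\par\medskip}
\newcommand{\pf}{\noindent{\bf Proof.}\ }

\title{The converse of the K\"unneth formula in the quantum cohomology of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Fano manifold is a product if and only if its small quantum cohomology ring is a tensor product. The main tool is an inequality for point descendants, which shows how any fibration of a Fano manifold affects an eigenvalue of quantum multiplication by the first Chern class. As applications we determine the types of all tensor decompositions of the quantum cohomology of a Fano manifold, and we show that a Fano manifold which is symplectically deformation equivalent to a product is biholomorphic to a product.
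\end{abstract}

\maketitle

\head{0. Introduction}

The quantum cohomology of a product is the tensor product of the quantum cohomologies of the factors. This K\"unneth formula was formulated by Kontsevich and Manin [KM], [KMK], made explicit by Kaufmann [Ka], and proved for all projective manifolds by Behrend [B]. It leaves open whether every tensor decomposition has a geometric origin. For ordinary cohomology the answer is no: the complex cohomology ring of the plane blown up in a point is a tensor product. For arbitrary projective manifolds it is no in quantum cohomology too, as the Hirzebruch surface $\mathbb F_2$ shows. In this paper we prove that the answer is yes for all Fano manifolds.

Let $X$ be a Fano manifold. Fix a decomposition $H^2(X,\R)=N'\oplus N''$ into non-zero subspaces, and write $c_1(X)=c'+c''$ accordingly. We say that the Mori cone \emph{splits} if each extremal ray is annihilated by $N'$ or by $N''$.

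\begin{stmt}{Theorem A.}
The following conditions are equivalent.
\begin{itemize}
\item[(a)] $X\cong X'\times X''$ with $N'=H^2(X',\R)$ and $N''=H^2(X'',\R)$.
\item[(b)] The small quantum cohomology ring $QH(X)$ is a tensor product of type $(N',N'')$.
\item[(c)] The Mori cone splits, and there are finitely many linear forms in $(u,v)$ whose values include, for all $u,v>0$, the eigenvalues of $c_1\star$ at $Q^\beta=u^{c'\cdot\beta}v^{c''\cdot\beta}$.
\item[(d)] The Mori cone splits, and the quantum period factors: $G=G'G''$.
\end{itemize}
\end{stmt}

The notation is explained in \S1. Condition (b) concerns only the ring and its divisor classes. It does not involve the Poincar\'e pairing, the flat structure or the higher order products, and it holds in particular when the Frobenius manifold of $X$ is a tensor product compatibly with the Novikov variables.

In \S2 we show that (b) forces the Mori cone to split. This yields a finite morphism from $X$ to a product, and the main difficulty is to show that $X$ itself is a product. We deal with it in \S3 by studying an arbitrary morphism $\pi\colon X\to\PP^n$. Put $M=\pi^*\mathcal O(1)$, let $\tau_M(s)$ be the growth rate of the quantum period at $Q^\beta=s^{M\cdot\beta}$, and let $\tau_M(0)$ be its limit for $s\to0$. For $s>0$ this rate is zero or an eigenvalue of $c_1\star$.

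\begin{stmt}{Theorem B.}
Let $g\colon\PP^1\to X$ be a free curve of class $\gamma$. Suppose that the map
$$d\pi\colon H^0(g^*T_X(-\infty))\to H^0(g^*\pi^*T_{\PP^n})$$
has rank $r>0$. Then there is a constant $C>0$ such that for all small $s>0$
$$\tau_M(s)\ \ge\ \tau_M(0)+C\,s^{(M\cdot\gamma)/r}.$$
\end{stmt}

Thus quantum cohomology bounds the number of directions in which a rational curve can move in the base of a fibration. In \S4 we show that for a tensor product these bounds split the tangent bundle. This proves Theorem A and gives the following

\begin{stmt}{Corollary.}
Let $X$ be a Fano manifold with a K\"ahler form. Suppose that $X$ is symplectically deformation equivalent to a product $W'\times W''$ of closed symplectic manifolds of positive dimension. Then $X$ is biholomorphic to a product of two Fano manifolds whose real dimensions are those of $W'$ and $W''$.
\end{stmt}

The closest earlier result known to us is the theorem of Q.~Li [Li] that in a connected family of Fano manifolds all fibers are products if one of them is. It is a special case of the Corollary. Gromov--Witten invariants are also the tool in the recent proof of the generalized Mukai conjecture [OAI], whose equality case characterizes products of projective spaces.

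Several ideas are taken from elsewhere. The use of the hard Lefschetz theorem to locate extremal rays is due to Wi\'sniewski [W]. The interpretation of the $J$-function as an equivariant volume of a space of based maps goes back to Givental [Gi] and Braverman [Br]. Point descendants were related to naive curve counts by Mandel [Ma], and their positivity in classes of simple free curves is used by Wu [Wu]. Proposition 3.2.1 is a version of these facts. For the link between the growth of the quantum period and the spectrum of $c_1\star$ see [GGI]. The new ingredient is the inequality (3.4), which separates two scales of weights.

\sub{0.1 Notation.}
We work over $\C$. Throughout, $X$ is a Fano manifold of dimension $m$. We put $H^*=H^*(X,\C)$, $\Gamma=H_2(X,\mathbb Z)/\text{torsion}$ and $d(\beta)=c_1\cdot\beta$. An invariant of class $\beta\in\Gamma$ is the sum over the integral classes above $\beta$. The number of effective classes of degree $n$ is bounded by a polynomial in $n$.

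\head{\S1 Tensor decompositions and the quantum period}

\sub{1.1 The small quantum ring.}
Let $\Lambda$ be the ring with $\C$-basis $1$ and the $Q^\beta$ with $\beta\in\Gamma$, $d(\beta)>0$. It is graded by $\deg Q^\beta=2d(\beta)$. The small quantum ring is $QH(X)=(H^*\otimes\Lambda,\star)$. By the divisor axiom a class $D\in H^2$ acts by
\begin{equation}\tag{1.1}
D\star{}=D\cup{}+\sum_{\beta\ne0}(D\cdot\beta)\,Q^\beta\,\Theta_\beta,\qquad(\Theta_\beta a,b)=\langle a,b\rangle_{0,2,\beta}.
\end{equation}

\sub{1.2 Tensor decompositions.}
Let $\Gamma'\subseteq\Gamma$ be the annihilator of $N''$ and $\Gamma''$ the annihilator of $N'$. Let $\Lambda',\Lambda''\subseteq\Lambda$ be the subrings spanned by the corresponding monomials.

\sub{1.2.1 Definition.}
$QH(X)$ is a \emph{tensor product of type $(N',N'')$} if it contains a graded $\Lambda'$-subalgebra $B'\supseteq N'$ and a graded $\Lambda''$-subalgebra $B''\supseteq N''$ with the following property. They have homogeneous bases $(a_i')$ over $\Lambda'$ and $(a_j'')$ over $\Lambda''$ such that the products $a'_i\star a''_j$ form a $\Lambda$-basis of $QH(X)$.

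\smallskip
If $X=X'\times X''$, the K\"unneth formula for three-point invariants ([B]; see [Ka, (4.13)]) gives such a decomposition, with $B'=QH(X')$ and $B''=QH(X'')$.

\begin{stmt}{1.2.2 Lemma.}
Suppose that $QH(X)$ is a tensor product of type $(N',N'')$.
\begin{itemize}
\item[(i)] $H^*=A'\otimes A''$ for graded subalgebras $A'\supseteq N'$ and $A''\supseteq N''$.
\item[(ii)] There is a degree preserving automorphism $T=1+\sum_\beta Q^\beta T_\beta$ of the $\Lambda$-module $H^*\otimes\Lambda$ such that $E_D:=T^{-1}(D\star)T$ has entries in $\Lambda'$ for $D\in N'$, and in $\Lambda''$ for $D\in N''$.
\item[(iii)] The eigenvalues of $c_1\star$ satisfy the condition in Theorem A(c).
\end{itemize}
\end{stmt}

\pf Denote reduction modulo $\Lambda_{>0}$ by a bar. For (i) take $A'=\bar B'$ and $A''=\bar B''$. For (ii) define $T$ by $\bar a_i'\cup\bar a_j''\mapsto a_i'\star a_j''$.

For (iii) note that $c''\cdot\beta=0$ and $c'\cdot\beta=d(\beta)$ on $\Gamma'$. So the specialization of $E_{c'}$ depends only on $u$. By homogeneity it is conjugate to $u$ times its value at $u=1$. The same holds for $E_{c''}$ and $v$. These two operators commute, and their sum is conjugate to $c_1\star$. \qed

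\sub{1.3 The quantum period.}
Put $J_0=1$, $J_\beta=0$ if $d(\beta)=1$, and
$$J_\beta=\langle\psi^{d(\beta)-2}[pt]\rangle_{0,1,\beta}\qquad\text{if }d(\beta)\ge2.$$
The \emph{quantum period} is $G=\sum_\beta J_\beta Q^\beta$, the sum being over effective classes. We write $G'$ and $G''$ for the partial sums over $\Gamma'$ and $\Gamma''$.

Define $S=\sum_\beta Q^\beta S_\beta$ by $S_0=[pt]$ and $(S_\beta,a)=\sum_k\langle a,\psi^k[pt]\rangle_{0,2,\beta}$. The quantum differential equation [CK, \S10.2] and the string equation give
\begin{equation}\tag{1.2}
\sum_\beta d(\beta)\,Q^\beta S_\beta=c_1\star S,\qquad(S,1)=G.
\end{equation}
The operator $d(\beta)-c_1\cup$ is invertible for $\beta\ne0$, so (1.2) determines $S$ from $S_0$. For a product $X'\times X''$ it follows that $S=S'\otimes S''$, and hence $G=G'G''$.

\sub{1.4 Rational curves.}
A non-constant map $g\colon\PP^1\to X$ is \emph{free} if $g^*T_X$ is globally generated, and \emph{very free} if $g^*T_X(-1)$ is. For a free map of class $\gamma$ one has $h^0(g^*T_X(-1))=d(\gamma)\geq 2$. We use the following results.
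\begin{itemize}
\item[(R1)] The Mori cone of $X$ is spanned by finitely many classes of rational curves. Extremal rays can be contracted, and nef line bundles are semiample [KoM, Ch.~3].
\item[(R2)] Every rational curve through a very general point of $X$ is free [Ko, II.3.11].
\item[(R3)] Any two points of $X$ lie on a very free curve [Ko, IV.3.9, V.2.13]. A general deformation of a free curve avoids a given closed set of codimension at least two, and meets a given dense open set [Ko, II.3.7].
\item[(R4)] An infinite family of rational curves of a fixed class through two distinct points has a reducible or non-reduced limit with rational components [Ko, II.5].
\item[(R5)] If $T_X=V'\oplus V''$ with integrable summands, then $X\cong X'\times X''$, and $V',V''$ are the pull-backs of $T_{X'},T_{X''}$. This holds for all rationally connected projective manifolds [Ho, Theorem 1.4].
\end{itemize}

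\head{\S2 The Mori cone of a tensor product}

Call $D\in H^2(X,\R)$ a \emph{Lefschetz class} if $D^k\colon H^{m-k}\to H^{m+k}$ is bijective for all $k$. The Lefschetz classes form a Zariski open set which contains the ample classes.

\begin{stmt}{2.1 Lemma.}
If $H^*=A'\otimes A''$ as in 1.2.2(i), then the set of Lefschetz classes is a product $U'\times U''$ of non-empty Zariski open subsets of $N'$ and $N''$.
\end{stmt}

\pf A graded vector space with an endomorphism $D$ of degree two is a direct sum of Jordan strings $a,Da,\dots,D^ja$. Call $\deg a+j$ the center of such a string. A class is Lefschetz exactly when all its strings in $H^*$ have center $m$. By the Clebsch--Gordan rule, the tensor product of two strings is a sum of strings whose center is the sum of the two centers.

So $D'+D''$ is Lefschetz if and only if all strings of $D'$ in $A'$ have one center and all strings of $D''$ in $A''$ have one center. Indeed, these centers are then the mean degrees of $A'$ and $A''$, which add up to $m$. Thus the set of Lefschetz classes is a product. Its factors are open because the set is open. \qed

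\begin{stmt}{2.2 Lemma.}
Let $\phi\colon X\to Z$ be the contraction of an extremal ray $R$. Suppose that the pull-back of some ample line bundle on $Z$ is a Lefschetz class. Then there is a class $\sigma\in R\cap\Gamma$ with $d(\sigma)=1$ and $\Theta_\sigma\ne0$.
\end{stmt}

\pf By [CM, Proposition 2.2.7] the hypothesis implies that $\phi$ is semismall, that is, $\dim X\times_ZX\le m$.

Let $\sigma$ be the class of a rational curve in $R$ of minimal degree. Since $R$ is extremal, a stable map of genus zero and class $\sigma$ has exactly one non-constant component, and this component maps birationally onto its image. Consider
$$ev\colon\Mb_{0,2}(X,\sigma)\to X\times_ZX.$$
At a general point of any irreducible component of the source the two marked points have distinct images. By (R4), $ev$ is generically finite on every component. So all components have dimension at most $m$.

They also have at least the virtual dimension $m+d(\sigma)-1$. Hence $d(\sigma)=1$, the dimension is the expected one, and the virtual class is the fundamental class. Its image in $X\times X$ is a non-zero effective cycle, and therefore non-zero in homology. This says that $\Theta_\sigma\neq0$. \qed

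\begin{stmt}{2.3 Proposition.}
If $QH(X)$ is a tensor product of type $(N',N'')$, then the Mori cone splits.
\end{stmt}

\pf Let $R$ be an extremal ray with contraction $\phi\colon X\to Z$. The pull-backs of ample line bundles on $Z$ are Zariski dense in the hyperplane $R^\perp\subset H^2(X,\R)$.

Suppose first that none of them is a Lefschetz class. Then $R^\perp$ does not meet $U'\times U''$. Being irreducible, it lies in $(N'\setminus U')\times N''$ or in $N'\times(N''\setminus U'')$. In the first case the projection $R^\perp\to N'$ is not onto, so $N''\subseteq R^\perp$. In the second case $N'\subseteq R^\perp$.

Now suppose that one of them, say $A$, is a Lefschetz class. Take $\sigma$ as in 2.2 and assume that $\sigma\notin\Gamma'\cup\Gamma''$. Then $Q^\sigma$ does not occur in $E_D$ for any $D\in H^2(X,\R)$. Since $d(\sigma)=1$, the monomial $Q^\sigma$ is not a product of two monomials of positive degree. Comparing the coefficients of $Q^\sigma$ in $(D\star)T=TE_D$ and using (1.1), we obtain
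\begin{equation}\tag{2.1}
(D\cdot\sigma)\,\Theta_\sigma=[T_\sigma,D\cup{}].
\end{equation}
For $D=A$ this says that $T_\sigma$ commutes with $A\cup$. The Lefschetz class $A$ makes $\operatorname{End}(H^*)$ an $\mathfrak{sl}_2$-module, in which $T_\sigma$ has negative weight and is killed by the raising operator. Hence $T_\sigma=0$. Taking $D$ ample in (2.1) gives $\Theta_\sigma=0$, a contradiction. \qed

\head{\S3 Point descendants and fibrations}

In this section we fix a very ample line bundle $L=-\kappa K_X$ and a morphism $\pi\colon X\to\PP^n$, and put $M=\pi^*\mathcal O(1)$. The letter $E$ stands for either $L$ or $M$. The corresponding morphism is written $f_E\colon X\to\PP(V_E)$, where $\PP(V_E)$ is the space of lines in $V_E$. We fix bases of $V_L$ and $V_M$.

\sub{3.1 Multiplicities.}
Let $\C^*$ act on an affine space with coordinates of positive weights. Let $Z$ be a reduced closed invariant subset of pure dimension $d$, and let $H_Z(q)$ be the Hilbert series of its coordinate ring. Put
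$$\mult Z=\lim_{q\to1^-}(1-q)^dH_Z(q)>0,\qquad\mult\emptyset=0.$$
In the localized equivariant Chow group of the affine space, with equivariant parameter $z$, one has
\begin{equation}\tag{3.1}
[Z]=\mult(Z)\,z^{-d}\,[0].
\end{equation}
This is clear for coordinate subspaces and follows in general by Gr\"obner degeneration; cf.\ [Bri, \S4].

\sub{3.2 Cones of based maps.}
Let $t$ be the coordinate on $\PP^1$. Choose $y\in X$ and non-zero vectors $y_E\in V_E$ over $f_E(y)$. If $g\colon\PP^1\to X$ has class $\beta$ and $g(\infty)=y$, then $f_E\circ g$ is given by a unique nowhere vanishing polynomial with values in $V_E$ of the form
$$P_E(g)=y_E\,t^{E\cdot\beta}+\text{lower terms}.$$

Fix a very general point $x$ and vectors $x_L,x_M$ over it. Let $\A_\beta$ be the affine space of all pairs of polynomials $(P_L,P_M)$ with leading terms $x_Et^{E\cdot\beta}$. Give the coefficients of $t^k$ in $P_E$ the weight $E\cdot\beta-k>0$. These are the weights of the action which rescales $t$.

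Let $\Mor_\beta(x)$ be the space of maps of class $\beta$ with $\infty\mapsto x$. By (R2) it is empty or smooth of pure dimension $d(\beta)$, and it injects into $\A_\beta$. Denote the closure of its image by $Z_\beta$.

\begin{stmt}{3.2.1 Proposition.}
$J_\beta=\mult Z_\beta$. In particular $J_\beta\ge0$.
\end{stmt}

\pf For $\beta=0$ both sides equal $1$. Let $\beta\neq0$ and $d=d(\beta)$. In $\Mb_{0,1}(X\times\PP^1,(\beta,1))$ consider the fiber of the evaluation map over $(x,\infty)$. Let $U$ be its open part where no vertical component lies over $\infty$. It carries an equivariant virtual class of dimension $d$.

A point of $U$ consists of a map $h\in\Mor_{\beta_0}(x)$ and of vertical trees of non-zero classes $\gamma_1,\dots,\gamma_k$, attached at points $t_1,\dots,t_k\in\A^1$. By [Gi] and [LLY, Lemma 2.6] the formula
$$P_E=P_E(h)\prod_j(t-t_j)^{E\cdot\gamma_j}$$
defines an equivariant morphism $\varphi\colon U\to\A_\beta$. It is the restriction of a morphism from the whole fiber to a product of projective spaces of polynomials. As $L$ is ample, $U$ is the preimage of the open set where there is no base point at $\infty$. Hence $\varphi$ is proper.

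The fixed locus in $U$ is the fiber over $x$ of $\Mb_{0,1}(X,\beta)\to X$, attached at $t=0$. Its virtual normal bundle has Euler class $z(z-\psi)$. Virtual localization [GP] gives
\begin{equation}\tag{3.2}
\varphi_*[U]^{vir}=\Big\langle\frac{[pt]}{z(z-\psi)}\Big\rangle_{0,1,\beta}[0]=J_\beta\,z^{-d}\,[0].
\end{equation}

We claim that the points with $k\ge1$ have an image of dimension less than $d$. This image is parametrized by $h$, which has $d(\beta_0)$ parameters, and by the $t_j$. If $d(\gamma_j)\ge2$, then $t_j$ contributes at most $1\le d(\gamma_j)-1$ parameters. If $d(\gamma_j)=1$, then $h(t_j)$ lies in the closed set swept out by rational curves of degree one. These curves are not free, so this set does not contain $x=h(\infty)$. Thus there are only finitely many choices of $t_j$ for a given $h$. In total the dimension is at most $d-k$, as claimed.

Consequently $\varphi(U)$ has dimension at most $d$, and its components of dimension $d$ are those of $Z_\beta$. Over a dense open subset of $Z_\beta$, the stack $U$ is the unobstructed space $\Mor_\beta(x)$ and $\varphi$ is injective. Hence $\varphi_*[U]^{vir}=[Z_\beta]$. Now compare (3.1) and (3.2). \qed

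\sub{3.3 The gluing inequality.}
For a free curve $g$ put
\begin{equation}\tag{3.3}
r(g)=\operatorname{rank}\big(H^0(g^*T_X(-\infty))\to H^0(g^*\pi^*T_{\PP^n})\big).
\end{equation}

\begin{stmt}{3.3.1 Proposition.}
Let $g_0$ be a free curve of class $\gamma$ with $r=r(g_0)>0$. Then for $\beta$ effective or zero
\begin{equation}\tag{3.4}
J_{\beta+\gamma}\ \ge\ \frac{J_\beta}{\big(M\cdot(\beta+\gamma)\big)^{r}\,\big(L\cdot(\beta+\gamma)\big)^{d(\gamma)-r}}.
\end{equation}
\end{stmt}

\pf We may assume $J_\beta>0$. The proof has three steps.

\smallskip
\emph{Step 1: parameters for curves of class $\gamma$.}
Index the non-leading coefficients of $P_L(g)$ and $P_M(g)$, for $g$ of class $\gamma$, by triples $\alpha=(E,i,k)$. Here $i$ numbers the basis of $V_E$ and $0\le k<E\cdot\gamma$. Call these coefficients $c_\alpha(g)$.

On the space of maps with a fixed value at $\infty$, the coefficients of type $L$ define an immersion. Those of type $M$ have rank $r$ at $g_0$. So there is a set $I$ of $d(\gamma)$ indices, exactly $r$ of type $M$, such that the $c_\alpha$ with $\alpha\in I$ are local coordinates at $g_0$ on this space. This property is open and does not depend on the choice of the leading vectors. Let $\mathcal F\subseteq\Mor(\PP^1,X)$ be an open neighborhood of $g_0$ consisting of free maps which have it.

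Evaluation at $\infty$ is smooth on $\mathcal F$, so its image $X^\circ$ is open. For each $y\in X^\circ$ the functions $c_\alpha$, $\alpha\in I$, are algebraically independent on the fiber $\mathcal F_y$. We choose the very general point $x$ in $X^\circ$. Then the maps $h$ with $h(0)\in X^\circ$ are dense in $\Mor_\beta(x)$, as one sees by translating $t$.

\smallskip
\emph{Step 2: smoothing.}
Let $h\in\Mor_\beta(x)$ with $y=h(0)\in X^\circ$. Use $y_E=P_E(h)(0)$ as leading vectors at $y$, and let $g\in\mathcal F_y$. Blow up $\PP^1\times\Delta$ at $(t,\epsilon)=(0,0)$, where $\Delta$ is a disc. The exceptional curve has coordinate $\xi=t/\epsilon$, and the central fiber $C$ is obtained by gluing $t=0$ to $\xi=\infty$.

The maps $h(t)$ and $g(\xi)$ define $F_0\colon C\to X$. Both $h^*T_X(-1)$ and $g^*T_X(-1)$ have vanishing $H^1$, so $H^1(C,F_0^*T_X(-\infty))=0$. By [Ko, II.1.7], after shrinking $\Delta$, the map $F_0$ extends to the whole family with the section $t=\infty$ mapping to $x$. This gives maps $F_\epsilon\in\Mor_{\beta+\gamma}(x)$ for $\epsilon\ne0$. We claim that for $\epsilon\to0$
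\begin{equation}\tag{3.5}
P_E(F_\epsilon)(t)\to t^{E\cdot\gamma}P_E(h)(t),\qquad
\epsilon^{-E\cdot\gamma}P_E(F_\epsilon)(\epsilon\xi)\to P_E(g)(\xi).
\end{equation}

It suffices to check this after applying a linear form $\ell$ on $V_E$ with $\ell(x_E)\ell(y_E)\ne0$, since such forms span the dual space. Write $\ell P_E(F_\epsilon)=\ell(x_E)\prod_j(t-t_j(\epsilon))$. The $t_j(\epsilon)$ form the pull-back of the hyperplane $\ell=0$. This divisor avoids the node of $C$ and the section $t=\infty$. So $E\cdot\beta$ of the $t_j(\epsilon)$ tend to the zeros of $\ell P_E(h)$. For the other $E\cdot\gamma$, the quotients $t_j(\epsilon)/\epsilon$ tend to the zeros of $\ell P_E(g)$. Both limits in (3.5) follow, the second because $\ell P_E(h)(0)=\ell(y_E)$.

\smallskip
\emph{Step 3: independent functions on $Z_{\beta+\gamma}$.}
Identify the coefficients of $t^{k}$ with $k\geq E\cdot\gamma$ on $\A_{\beta+\gamma}$ with the coefficients of $t^{k-E\cdot\gamma}$ on $\A_\beta$. This preserves weights. The remaining coordinates $Y_\alpha$ are indexed by the triples of Step 1. The weight $w_\alpha$ of $Y_\alpha$ is at most $E\cdot(\beta+\gamma)$. Put $e_\alpha=E\cdot\gamma-k>0$. By (3.5),
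$$Y_\alpha(F_\epsilon)=\epsilon^{e_\alpha}\big(c_\alpha(g)+o(1)\big),\qquad p(F_\epsilon)\to p(h)\quad\text{for }p\in\C[\A_\beta].$$

Choose a graded complement $V\subseteq\C[\A_\beta]$ to the ideal of $Z_\beta$. We claim that no non-zero element
$$\Psi=\sum_\nu p_\nu Y^\nu\in V\otimes\C[Y_\alpha:\alpha\in I]$$
vanishes on $Z_{\beta+\gamma}$. Suppose that $\Psi$ does. Let $e$ be the minimum of $e(\nu)=\sum_\alpha\nu_\alpha e_\alpha$ over the $\nu$ with $p_\nu\ne0$. By the density in Step 1 we can choose $h$ with $h(0)\in X^\circ$ such that $p_\nu(h)\ne0$ for some $\nu$ with $e(\nu)=e$. For every $g\in\mathcal F_{h(0)}$ we then get
$$0=\lim_{\epsilon\to0}\epsilon^{-e}\,\Psi(F_\epsilon)=\sum_{e(\nu)=e}p_\nu(h)\,c(g)^\nu.$$
This contradicts the algebraic independence of the $c_\alpha$.

The claim gives, for $0<q<1$,
$$H_{Z_{\beta+\gamma}}(q)\ \ge\ H_{Z_\beta}(q)\prod_{\alpha\in I}(1-q^{w_\alpha})^{-1}.$$
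Multiply by $(1-q)^{d(\beta+\gamma)}$, let $q\to1$ and apply 3.2.1. We obtain $J_{\beta+\gamma}\ge J_\beta/\prod_{\alpha\in I}w_\alpha$, which implies (3.4). \qed

\sub{3.4 The growth of the quantum period.}
Put $\hat J_\beta=d(\beta)!\,J_\beta$. For a nef class $D$ and $s>0$ define
\begin{equation}\tag{3.6}
\tau_D(s)=\limsup_{d(\beta)\to\infty}\big(\hat J_\beta\,s^{D\cdot\beta}\big)^{1/d(\beta)}.
\end{equation}
This function is non-decreasing in $s$, and we put $\tau_D(0)=\lim_{s\to0}\tau_D(s)$. By 0.1 we also have $\tau_D(s)=\limsup_n(n!\,G_n)^{1/n}$, where $\sum_n G_nt^n$ is the value of $G$ at $Q^\beta=s^{D\cdot\beta}t^{d(\beta)}$.

\begin{stmt}{3.4.1 Lemma.}
For $s>0$ the number $\tau_D(s)$ is finite. It is zero or an eigenvalue of $c_1\star$ at $Q^\beta=s^{D\cdot\beta}$.
\end{stmt}

\pf Let $A$ be this specialization of $c_1\star$ on the even cohomology, and let $\mu$ act on $H^{2p}$ by $p$. At $Q^\beta=s^{D\cdot\beta}t^{d(\beta)}$ the operator $c_1\star$ equals $t\cdot t^{-\mu}At^\mu$. Write $t^\mu S=\sum_nR_nt^n/n!$. Then (1.2) becomes
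$$(n-\mu)R_n=nAR_{n-1}.$$
Hence $R(\zeta)=\sum_n R_n\zeta^n$ converges near $0$ and satisfies
$$(1-\zeta A)\,\zeta R'(\zeta)=(\mu+\zeta A)R(\zeta).$$
So $R$ continues analytically along any path which avoids $0$ and the reciprocals of the eigenvalues of $A$.

The component of $R$ in $H^{2m}$ is $\sum_n(n+m)!\,G_n\zeta^{n+m}$. It has non-negative coefficients and radius of convergence $1/\tau_D(s)$. If this radius is finite, it is a singular point by Pringsheim's theorem. \qed

\sub{3.4.2 Proof of Theorem B.}
Write $\tau=\tau_M$, $p=M\cdot\gamma$ and $d=d(\gamma)$. We have $0<r\le d$, and $p>0$ because $r>0$. Applying (3.4) $k$ times gives
\begin{equation}\tag{3.7}
J_{\beta+k\gamma}\ge J_\beta\,\big(M\cdot\beta+kp\big)^{-kr}\big(\kappa(d(\beta)+kd)\big)^{-k(d-r)}.
\end{equation}

For $\beta=0$, Stirling's formula turns this into $\hat J_{k\gamma}\ge C^{kd}$ with some $C>0$. So $\tau(s)\ge Cs^{p/d}\ge Cs^{p/r}$ for $s\le1$. This proves the theorem if $\tau(0)=0$.

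Let $\tau(0)>0$. Take a sequence $s_i\to0$ in $(0,1)$. Since $\tau(s_i)\ge\tau(0)$, there are classes $\beta_i$ of degrees $n_i\to\infty$ with
$$\big(\hat J_{\beta_i}s_i^{M\cdot\beta_i}\big)^{1/n_i}\ge(1-1/i)\,\tau(0).$$
The numbers $\hat J_{\beta_i}^{1/n_i}$ are bounded, because $\tau(1)$ is finite. It follows that
$$M\cdot\beta_i=o(n_i),\qquad\liminf_i\hat J_{\beta_i}^{1/n_i}\ge\tau(0).$$

Fix $0<\delta\le1$ and put $k_i=\lfloor\delta n_i\rfloor$. We have $(n_i+k_id)!\ge n_i!\,n_i^{k_id}$. In (3.7) the powers of $n_i$ therefore cancel, and we get
$$\hat J_{\beta_i+k_i\gamma}\ge\hat J_{\beta_i}\Big((\delta p+o(1))^{-r}\big(\kappa(1+d)\big)^{r-d}\Big)^{k_i}.$$
Multiply by $s^{M\cdot(\beta_i+k_i\gamma)}$, take $n_i$-th roots and let $i\to\infty$. With $C_0=p^{-r}(\kappa(1+d))^{r-d}$ the result is
\begin{equation}\tag{3.8}
\tau(s)^{1+\delta d}\ge\tau(0)\,\big(C_0\,s^p\,\delta^{-r}\big)^\delta.
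\end{equation}

Define $C_1>0$ by $C_0C_1^{-r}=2\tau(1)^d$. For small $s$ we may take $\delta=C_1s^{p/r}$. Since $\tau(s)\le\tau(1)$, (3.8) gives
$$\tau(s)\ge2^\delta\,\tau(0)\ge\tau(0)+\tau(0)\,C_1\log2\cdot s^{p/r}.\qquad\qed$$

\head{\S4 The converse of the K\"unneth formula and applications}

\begin{stmt}{4.1 Proposition.}
Suppose that the Mori cone splits. Then $c'$ and $c''$ are nef. Suppose further that there is a constant $B$ such that, for $D=c'$, $D=c''$ and all small $s$,
\begin{equation}\tag{4.1}
\tau_D(s)\le\tau_D(0)+Bs.
\end{equation}
Then condition (a) of Theorem A holds.
\end{stmt}

\pf The extremal rays are rational and span $H_2(X,\R)$. So $N'$ and $N''$ are rational subspaces. On each extremal ray one of $c',c''$ vanishes and the other equals $c_1$. Hence $c'$ and $c''$ are nef rational classes, and they are non-zero.

By (R1) a suitable positive multiple of each defines a morphism to a projective space. Call these morphisms $\pi'$ and $\pi''$. They are non-constant, and $(\pi',\pi'')$ is finite because $c'+c''$ is ample. Put
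$$\K'=\ker d\pi'',\qquad\K''=\ker d\pi'.$$
These are saturated integrable subsheaves of $T_X$, of rank less than $m$, with $\K'\cap\K''=0$. They are subbundles on an open set $X_1$ whose complement has codimension at least two.

Let $g$ be a general deformation of any very free curve, and let $\gamma$ be its class. By (R3) it lies in $X_1$, and it meets the open set where $d\pi'$, $d\pi''$ and $(d\pi',d\pi'')$ have maximal rank. For $\pi=\pi''$ the kernel of the map in (3.3) is therefore $H^0(g^*\K'(-\infty))$. Thus
$$r(g)=d(\gamma)-h^0(g^*\K'(-1)).$$
Here $M=jc''$ for some integer $j$, and $\tau_M(s)=\tau_{c''}(s^j)$. If $r(g)>0$, Theorem B gives
$$\tau_{c''}(s)\ge\tau_{c''}(0)+Cs^{(c''\cdot\gamma)/r(g)}.$$
Comparing with (4.1) for $s\to0$, we find $r(g)\le c''\cdot\gamma$. This also holds if $r(g)=0$. Together with the same argument for $\pi'$ we obtain
\begin{equation}\tag{4.2}
h^0(g^*\K'(-1))\ge c'\cdot\gamma,\qquad h^0(g^*\K''(-1))\ge c''\cdot\gamma.
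\end{equation}

The right hand sides add up to $d(\gamma)=h^0(g^*T_X(-1))$. So the injective sheaf map $g^*\K'(-1)\oplus g^*\K''(-1)\to g^*T_X(-1)$ is onto on global sections. The target is globally generated, so this map is an isomorphism.

In particular the ranks of $\K'$ and $\K''$ add up to $m$. On $X_1$ the map $\K'\oplus\K''\to T_X$ degenerates along an effective divisor. Its closure $\Sigma$ satisfies $\Sigma\cdot\gamma=0$ for the class $\gamma$ of every very free curve. If $\Sigma\neq0$, then (R3) gives a very free curve through a point of $\Sigma$ and a point outside $\Sigma$, which is a contradiction. Hence $\Sigma=0$. The sheaves are reflexive, so
$$T_X=\K'\oplus\K''.$$

Both summands are non-zero. By (R5), $X\cong X'\times X''$ with $\K'$ tangent to $X'$ and $\K''$ tangent to $X''$. Curves in the slices $X'\times\{pt\}$ are contracted by $\pi''$. They have $c''$-degree zero, so they lie in the span of the rays annihilated by $N''$. In the same way curves in $\{pt\}\times X''$ are annihilated by $N'$. Therefore $N'\subseteq H^2(X',\R)$ and $N''\subseteq H^2(X'',\R)$, and equality follows by counting dimensions. \qed

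\sub{4.2 Proof of Theorem A.}
The K\"unneth formula gives (a)$\Rightarrow$(b). Proposition 2.3 and Lemma 1.2.2(iii) give (b)$\Rightarrow$(c). Together with 1.3 this also gives (a)$\Rightarrow$(d). It remains to derive (4.1) from each of (c) and (d). By symmetry we may take $D=c''$.

Assume (c). By 3.4.1, for each $s>0$ we have $\tau_D(s)=\lambda+\nu s$ with $(\lambda,\nu)$ in a fixed finite set. As $s\to0$ the left side tends to $\tau_D(0)$. So for small $s$ only pairs with $\lambda=\tau_D(0)$ occur, and (4.1) follows.

Assume (d). At $Q^\beta=s^{c''\cdot\beta}t^{d(\beta)}$ the period is $G'(t)G''(st)$. Let $\tau'$ and $\tau''$ be the growth rates (3.6) of $G'$ and $G''$ at $s=1$. They are finite by 3.4.1. The binomial formula gives $\tau_D(s)\le\tau'+s\tau''$. All coefficients are non-negative, so $\tau'\le\tau_D(0)$. This is (4.1). \qed

\sub{4.3 Applications.}

\sub{4.3.1 Proof of the Corollary.}
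We use three facts about symplectic Gromov--Witten invariants. They are invariant under symplectic deformation. They satisfy the product formula [HS]. On $X$ they agree with the algebraic invariants ([Hi] for the comparison with the classical definition in the semipositive case, and [LT], [Si]).

Identify $X$ with $W'\times W''$. Since $b_1(X)=0$, we have $H^2(X,\R)=N'\oplus N''$ with $N'=H^2(W',\R)\ne0$ and $N''=H^2(W'',\R)\neq0$. By the product formula the three-point invariants of each factor occur among those of $X$. So they vanish in non-zero classes of degree $\le0$. The same formula shows that $H^*(W',\C)\otimes\Lambda'$ and $H^*(W'',\C)\otimes\Lambda''$ satisfy Definition 1.2.1.

Theorem A gives $X\cong X'\times X''$ with $H^2(X',\R)=N'$ and $H^2(X'',\R)=N''$. Since $(c')^{\dim_\C X'}\neq0$, we have $\dim_\R X'\le\dim_\R W'$, and likewise for $X''$. Both inequalities must be equalities. \qed

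\begin{stmt}{4.3.2 Corollary.}
Write $X=X_1\times\dots\times X_k$, where each $X_i$ has positive dimension and is not a product. The types of the tensor decompositions of $QH(X)$ are exactly
$$N'=\bigoplus_{i\in I}H^2(X_i,\R),\qquad N''=\bigoplus_{i\notin I}H^2(X_i,\R),\qquad\emptyset\ne I\subsetneq\{1,\dots,k\}.$$
In particular none of the rings $QH(X_i)$ is a tensor product.
\end{stmt}

\pf By Theorem A it suffices to show that every decomposition $X\cong X'\times X''$ arises by grouping the factors. Line bundles on $X$ are exterior products of line bundles on the $X_i$. So the projection to $X'$ is a product of contractions $X_i\to X_i'$, and the projection to $X''$ is a product of contractions $X_i\to X_i''$. Each map $X_i\to X_i'\times X_i''$ is then an isomorphism, so one of $X_i',X_i''$ is a point. \qed

\begin{stmt}{4.3.3 Corollary.}
A Fano manifold of Picard number two is a product if and only if its quantum period is the product of its restrictions to the two extremal rays.
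\end{stmt}

\pf Let $N'$ and $N''$ be the annihilators of the two rays. Then the Mori cone splits, and any product decomposition has this type. Apply (a)$\Leftrightarrow$(d). \qed

\smallskip
For higher Picard number we do not know whether the hypothesis on the Mori cone can be dropped from (c) or (d).

\sub{4.4 Examples.}

\sub{4.4.1 The Fano condition is needed.}
The surface $\mathbb F_2$ is a deformation of $\PP^1\times\PP^1$, so it has the same quantum cohomology. Its anticanonical class is nef and big, but it is not a product.

\sub{4.4.2 The quantum corrections are needed.}
On $\mathbb F_1$ let $H$ be the class of a line and $F$ the class of a fiber. Both $F$ and $H-F/2$ have square zero, so $H^*$ is a tensor product. The exceptional curve is annihilated by neither class. Its contraction is semismall, and the decomposition is destroyed by the invariant of Lemma 2.2.

\sub{4.4.3 A finite cover of a product.}
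Let $X$ be the double cover of $\PP^1\times\PP^2$ branched along a smooth divisor of bidegree $(2,2)$. With the hyperplane classes $H',H''$ we have $c'=H'$ and $c''=2H''$, and the Mori cone splits. By the quantum Lefschetz theorem (cf.\ [CCGK], family 2--18),
$$G=e^{-2u}\sum_{a,b\ge0}\frac{(2a+2b)!}{a!^2\,b!^3\,(a+b)!}\,u^av^{2b}.$$
Stirling's formula gives
$$\tau_{c''}(s)=2+3\cdot16^{1/3}s^{2/3}+O(s^{4/3}).$$
The relative tangent sheaf of $X\to\PP^2$ has class $H'-H''$. So a general free curve of bidegree $(a,b)$ with $a\ge b>0$ has $r(g)=3b$, while $c''\cdot\gamma=2b$. The exponent in Theorem B is therefore attained. Its deviation from $1$ records the ramification of the cover.

\head{References}

\begingroup\small\parindent0pt\parskip3pt

[B] K. Behrend. \emph{The product formula for Gromov--Witten invariants.} J. Algebraic Geom. 8 (1999), 529--541.

[Br] A. Braverman. \emph{Instanton counting via affine Lie algebras I: equivariant $J$-functions of (affine) flag manifolds and Whittaker vectors.} CRM Proc. Lecture Notes 38 (2004), 113--132.

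[Bri] M. Brion. \emph{Equivariant Chow groups for torus actions.} Transform. Groups 2 (1997), 225--267.

[CCGK] T. Coates, A. Corti, S. Galkin and A. Kasprzyk. \emph{Quantum periods for 3-dimensional Fano manifolds.} Geom. Topol. 20 (2016), 103--256.

[CK] D. Cox and S. Katz. \emph{Mirror symmetry and algebraic geometry.} AMS, 1999.

[CM] M. A. de Cataldo and L. Migliorini. \emph{The hard Lefschetz theorem and the topology of semismall maps.} Ann. Sci. \'Ecole Norm. Sup. 35 (2002), 759--772.

[GGI] S. Galkin, V. Golyshev and H. Iritani. \emph{Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures.} Duke Math. J. 165 (2016), 2005--2077.

[Gi] A. Givental. \emph{Equivariant Gromov--Witten invariants.} Internat. Math. Res. Notices 1996, no. 13, 613--663.

[GP] T. Graber and R. Pandharipande. \emph{Localization of virtual classes.} Invent. Math. 135 (1999), 487--518.

[Hi] A. Hirschi. \emph{Properties of Gromov--Witten invariants defined via global Kuranishi charts.} Preprint 2023.

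[Ho] A. H\"oring. \emph{Uniruled varieties with split tangent bundle.} Math. Z. 256 (2007), 465--479.

[HS] A. Hirschi and M. Swaminathan. \emph{Global Kuranishi charts and a product formula in symplectic Gromov--Witten theory.} Selecta Math. 30 (2024).

[Ka] R. Kaufmann. \emph{The intersection form in $H^*(\overline M_{0n})$ and the explicit K\"unneth formula in quantum cohomology.} Internat. Math. Res. Notices 1996, no. 19, 929--952.

[KM] M. Kontsevich and Yu. Manin. \emph{Gromov--Witten classes, quantum cohomology, and enumerative geometry.} Comm. Math. Phys. 164 (1994), 525--562.

[KMK] M. Kontsevich and Yu. Manin, with an appendix by R. Kaufmann. \emph{Quantum cohomology of a product.} Invent. Math. 124 (1996), 313--339.

[Ko] J. Koll\'ar. \emph{Rational curves on algebraic varieties.} Springer, 1996.

[KoM] J. Koll\'ar and S. Mori. \emph{Birational geometry of algebraic varieties.} Cambridge University Press, 1998.

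[Li] Q. Li. \emph{Deformation of product of complex Fano manifolds.} arXiv:1803.03883.

[LLY] B. Lian, K. Liu and S.-T. Yau. \emph{Mirror principle I.} Asian J. Math. 1 (1997), 729--763.

[LT] J. Li and G. Tian. \emph{Comparison of algebraic and symplectic Gromov--Witten invariants.} Asian J. Math. 3 (1999), 689--728.

[Ma] T. Mandel. \emph{Fano mirror periods from the Frobenius structure conjecture.} arXiv:1903.12014.

[OAI] OpenAI. \emph{The generalized Mukai conjecture.} Preprint, September 2026.

[Si] B. Siebert. \emph{Algebraic and symplectic Gromov--Witten invariants coincide.} Ann. Inst. Fourier 49 (1999), 1743--1795.

[W] J. Wi\'sniewski. \emph{On deformation of nef values.} Duke Math. J. 64 (1991), 325--332. \emph{Rigidity of Mori cone for Fano manifolds.} arXiv:0905.3485.

[Wu] J. Wu. \emph{Point descendants and symplectic deformations.} arXiv:2612.42605.

\endgroup
\end{document}
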